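\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\pv}{pv}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\lea}{\lessapprox}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\nr}[1]{\lVert #1\rVert}
\newcommand{\ve}{\mathbf{e}}

\begin{document}
\title{Endpoint Besov theory for the Muskat equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the critical Besov spaces on which the Muskat equation is well-posed, for interfaces of any dimension $d$. The Cauchy problem is locally well-posed on $B^{1+d/p}_{p,q}(\R^d)$ if and only if $q<\infty$. The solution is global when the data are small in the Zygmund class $\dot B^1_{\infty,\infty}$, the largest of the critical spaces. No bound on the slope is assumed, and the initial interface may be nowhere differentiable. In particular, the well-posedness theorem of Alazard and Nguyen on $H^{3/2}(\R)$ extends to $H^{1+d/2}(\R^d)$. Uniqueness holds among all weak solutions which are H\"older continuous with exponent larger than $1/2$. The proof rests on an affine change of variables which removes the degeneracy of the equation at large slopes.
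\end{abstract}

\maketitle

\section{Introduction}

The Muskat equation is invariant under the scaling $f\mapsto\lambda^{-1}f(\lambda t,\lambda x)$. For one-dimensional interfaces, Alazard and Nguyen~\cite{AN} solved its Cauchy problem on the Sobolev space $H^{3/2}(\R)$ selected by this scaling: locally in time for all data, and globally for data which are small in $\dot H^{3/2}(\R)$. Our aim is to settle the same question in every dimension and for all the critical Besov spaces, up to the largest one, which is the Zygmund class
$$
B^1_{\infty,\infty}(\R^d)=\Big\{f\in L^\infty(\R^d)\,;\ \sup_{x,h}\frac{|f(x+h)+f(x-h)-2f(x)|}{|h|}<\infty\Big\}.
$$

Two obstacles have to be overcome. A Zygmund function has a slope only in an averaged sense, and this slope may diverge as the scale shrinks. Moreover, the equation linearized at a plane of slope $Q$ reads
\begin{equation}\label{symbol}
\partial_tv+\frac{1}{\jb{Q}}\Big(|D|^2-\frac{(Q\cdot D)^2}{\jb{Q}^2}\Big)^{1/2}v=0,\qquad \jb{Q}=\sqrt{1+|Q|^2}.
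\end{equation}
The diffusion thus degenerates at large slopes. When $d\ge2$ it does so at two different rates, $|Q|^{-2}$ along $Q$ and $|Q|^{-1}$ across it.

\subsection{Main result}
Consider two fluids of equal viscosity in a porous medium, separated by the graph of $f(t,\cdot)\colon\R^d\to\R$, with the heavier fluid below. After normalizing the physical constants, the contour equation of C\'ordoba and Gancedo~\cite{CG} is
\begin{equation}\label{M}
\partial_tf=N(f):=c_d\pv\int_{\R^d}\frac{h\cdot\delta_h\nabla f}{\big(|h|^2+(\delta_hf)^2\big)^{\frac{d+1}2}}\dd h,
\end{equation}
where $\delta_hf(x)=f(x+h)-f(x)$ and $c_d=\Gamma(\frac{d+1}2)\pi^{-\frac{d+1}2}$. The right-hand side has a divergence form which makes sense for H\"older functions (see \S\ref{S:nl}). By a \emph{solution} on $[0,T]$ we mean any distributional solution lying in $L^\infty(0,T;C^\theta(\R^d))$ for some $\theta>1/2$. All uniqueness and non-existence statements refer to this class.

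\begin{theorem}\label{T1}
Let $d\ge1$, $1\le p,q\le\infty$ and $B=B^{1+d/p}_{p,q}(\R^d)$.

$i)$ Assume $q<\infty$. Every $f_0\in B$ generates a unique solution $f$ of \eqref{M} on some interval $[0,T]$. It belongs to $C^0([0,T];B)$ and is smooth for $t>0$. The same $T$ works on a neighborhood of $f_0$, on which the flow map is continuous from $B$ to $C^0([0,T];B)$.

$ii)$ There are $\eps_0,C>0$, depending only on $d$, such that every $f_0\in B$ with
$$
\nr{f_0}_{\dot B^1_{\infty,\infty}}\le\eps_0
$$
generates a unique global solution. It is smooth for $t>0$, satisfies $\nr{f(t)}_B\le C\nr{f_0}_B$, and is continuous in time with values in $B$ if $q<\infty$.

$iii)$ Assume $q=\infty$. There is a Lipschitz function $f_0\in B$ for which the Cauchy problem has no solution on any interval $[0,T]$, $T>0$.
\end{theorem}

The case $p=q=2$ is the space $H^{1+d/2}(\R^d)$. The case $p=q=\infty$ of statement $ii)$ covers small multiples of the Weierstrass function $\sum_{n\ge1}2^{-n}\cos(2^nx_1)$.

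\subsection{Comparison with previous works}
The closest result is that of~\cite{AN}, which builds on~\cite{CL,AL} and concerns $d=1$, $p=q=2$. Already in this case Theorem~\ref{T1} gives more. Smallness in $\dot H^{3/2}$ is replaced by smallness in a weaker norm, and uniqueness no longer requires that $f_{xx}/\jb{f_x}\in L^2_{t,x}$. We neither use nor reprove the latter bound. Our uniqueness statement identifies the solutions of~\cite{AN} with those constructed here.

To our knowledge, the other well-posedness results at critical regularity assume a bounded slope. For $d=2$, Gancedo and Lazar~\cite{GL} and Alazard and Nguyen~\cite{AN3} work with Lipschitz data in $\dot H^2$. In any dimension, Chen, Nguyen and Xu~\cite{CNX} treat $C^1$ data, and H.~Q.~Nguyen~\cite{Ng} treats small data in $\dot B^1_{\infty,1}$. Very recently, Abels, Matioc and Walker~\cite{AMW} proved local well-posedness on $B^{1+1/p}_{p,1}(\R)$ for $1<p<\infty$. The papers~\cite{Ng,AMW} allow a viscosity jump, which we do not consider. The method of moduli of continuity~\cite{Cam,XCCHN} handles Lipschitz data under explicit conditions on the slopes. Those results are not contained in ours, since $\eps_0$ is small.

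For the semilinear Peskin problem, the Zygmund class was reached by Chen and Nguyen~\cite{CN}. For the Navier--Stokes equations, well-posedness holds in $\mathrm{BMO}^{-1}$~\cite{KT} but fails in the largest critical space~\cite{BP}. Theorem~\ref{T1} shows that the Muskat equation has no such gap. It applies in particular to bounded data whose gradient is small in $\mathrm{BMO}$.

Statement $iii)$ relies on the turning mechanism discovered by Castro, C\'ordoba, Fefferman, Gancedo and L\'opez-Fern\'andez~\cite{CCFGL}. As noted in~\cite{AN}, turning prevents the lifespan from being bounded below in terms of a critical norm. We show that for $q=\infty$ it prevents existence altogether.

\subsection{Strategy of the proof}

\subsubsection*{A norm which measures the lifespan}
In the spirit of~\cite{KT}, we treat the local and global problems together. Put $\ell(\rho)=1+\log\max\{1,\rho\}$ and, for $0<T\le\infty$,
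$$
\nr{f}_{Z_T}=\sup_{j\in\mathbb Z}\frac{2^j\nr{\Delta_jf}_{L^\infty}}{\ell(2^{-j}/T)}.
$$
This seminorm is non-decreasing in $T$ and equals $\nr{f}_{\dot B^1_{\infty,\infty}}$ for $T=\infty$. If $f$ is bounded, it tends to $\limsup_{j\to+\infty}2^j\nr{\Delta_jf}_{L^\infty}$ as $T\to0$. Let $\kappa_f(x)$ denote the largest absolute value of the principal curvatures of the graph of $f$ at $x$. The central result is the following.

\begin{theorem}\label{T2}
There are $\eps_0,C>0$, depending only on $d$, with the following property. Let $0<T\le\infty$ and $f_0\in L^\infty(\R^d)$ with $\nr{f_0}_{Z_T}\le\eps_0$. Then \eqref{M} has a unique solution with data $f_0$ up to time $T$. It is smooth for $t>0$, and
\begin{equation}\label{main1}
\nr{f(t)}_{Z_T}+t\nr{\kappa_{f(t)}}_{L^\infty}\le C\nr{f_0}_{Z_T}.
\end{equation}
Two such solutions $f,f'$ satisfy, for $1\le p\le\infty$,
\begin{equation}\label{main2}
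\nr{f(t)-f'(t)}_{L^p}\le C\nr{f_0-f'_0}_{L^p}.
\end{equation}
\end{theorem}

\subsubsection*{Removing the degeneracy}
Near a point where the slope is $Q$, we use orthonormal coordinates on the tangent plane, we measure the deviation $g$ from this plane vertically, and we divide time by $\jb Q$. The equation becomes
$$
\partial_sg=c_d\pv\int\frac{\delta_hg-h\cdot\nabla g}{\big(|h|^2+2(\ve\cdot h)\delta_hg+(\delta_hg)^2\big)^{\frac{d+1}2}}\dd h,\qquad \ve=\frac{Q}{\jb Q}.
$$
Its linear part is $-|D|g$, and the slope enters only through a vector $\ve$ of the unit ball. This observation plays the role of the null-type structure of~\cite{AN}.

\subsubsection*{Two coupled estimates}
The two quantities in \eqref{main1} are estimated together. A similar pairing of flatness and curvature occurs in the work of Hershkovits~\cite{Her} on mean curvature flow. We test the linearized equation against a Poisson kernel written in the above coordinates and moving with the interface. This is Levi's method of frozen coefficients; see~\cite{CHN} for another use of freezing in the Muskat problem. It gives the curvature bound and, after a paralinearization, a bound for each dyadic block. Because the equation is in divergence form, derivatives fall on the test function, and no summability over the scales is needed.

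\subsubsection*{Uniqueness and non-existence}
We prove a relative version of the $L^2$ identity of Constantin, C\'ordoba, Gancedo and Strain~\cite{CCGS}. It compares an arbitrary solution with a regular one, which gives uniqueness. It also forces any solution issued from a sum of smaller and smaller turning profiles to follow each of them, which gives statement $iii)$.

\subsection{Plan of the paper}
Section~\ref{S:2} collects basic facts about the equation, and Section~\ref{S:3} describes the interfaces satisfying \eqref{main1}. The linearized equation is studied in Section~\ref{S:4} and the paralinearization in Section~\ref{S:5}. The well-posedness statements are proved in Section~\ref{S:6}, and statement $iii)$ in Section~\ref{S:7}.

\subsection{Notations}
\begin{enumerate}
\item We fix a smooth radial $\chi\colon\R^d\to[0,1]$, equal to $1$ for $|x|\le1$ and to $0$ for $|x|\ge2$. For $j\in\mathbb Z$, $S_j=\chi(2^{-j}D)$ and $\Delta_j=S_j-S_{j-1}$.
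\item $\nr{f}_{\dot B^\alpha_{p,q}}$ is the $\ell^q(\mathbb Z)$ norm of $2^{j\alpha}\nr{\Delta_jf}_{L^p}$, and $\nr{f}_{B^\alpha_{p,q}}=\nr f_{L^p}+\nr{f}_{\dot B^\alpha_{p,q}}$ for $\alpha>0$.
\item $C^\theta$ is the space of bounded H\"older functions, with seminorm $[\cdot]_\theta$, and $C^n_b$ is the space of functions whose derivatives of order at most $n$ are bounded and continuous.
\item $\Pi_\sigma(y)=c_d\,\sigma(\sigma^2+|y|^2)^{-(d+1)/2}$ is the kernel of $e^{-\sigma|D|}$.
\item $a\les b$ means $a\le Cb$, and $a\sim b$ means $a\les b\les a$. Unless otherwise stated, constants depend only on $d$, and $\eps$ is smaller than a constant depending only on $d$.
\end{enumerate}

\section{Preliminaries about the Muskat equation}\label{S:2}

\subsection{About the nonlinearity}\label{S:nl}
Set
$$
R=R(x,h)=\big(|h|^2+(\delta_hf(x))^2\big)^{1/2},\qquad \Phi(a)=\int_0^a\jb{\beta}^{-d-1}\dd\beta .
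$$
We recall two known forms of the equation (compare~\cite{CCGS,Cam,CNX}). Let $f\in C^2_b$. Since $c_d\pv\int|h|^{-d-1}h\cdot\delta_h\nabla f\dd h=-|D|f$, we have
\begin{equation}\label{div}
N(f)=-|D|f+\dv J(f),\quad J(f)=c_d\int\frac{h}{|h|^d}\Big(\Phi\Big(\frac{\delta_hf}{|h|}\Big)-\frac{\delta_hf}{|h|}\Big)\dd h .
\end{equation}
Here
\begin{equation}\label{divJ}
\dv J(f)=c_d\int h\cdot\delta_h\nabla f\,\big(R^{-d-1}-|h|^{-d-1}\big)\dd h
\end{equation}
converges absolutely. Differentiating under the integral shows that $N$ is smooth from $C^{n+2}_b$ to $C^n_b$, with derivatives bounded on bounded sets.

Next, the divergence in $h$ of $h|h|^{-d}\Phi(\delta_hf/|h|)$ is $(h\cdot\nabla f(x+h)-\delta_hf)R^{-d-1}$. The flux of this field through small and large spheres tends to zero, because $\Phi$ is odd. Hence
\begin{equation}\label{UW}
N(f)=W-U\cdot\nabla f,\qquad (U,W)=c_d\pv\int\frac{(h,\delta_hf)}{R^{d+1}}\dd h .
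\end{equation}
The derivative of $N$ at $f$, applied to $v\in\R+H^{d+4}(\R^d)$, is
\begin{equation}\label{lin}
\mathcal Lv=c_d\dv\pv\int\frac{h\,\delta_hv}{R^{d+1}}\dd h .
\end{equation}
In \eqref{UW} and \eqref{lin} the even part of the integrand is integrable, so linear changes of the variable $h$ are allowed.

For H\"older functions we take \eqref{div} as the definition of $N$.

\begin{lemma}\label{L:weak}
Let $1/2<\theta'<\theta<1$. The map $N$ is continuous, and bounded on bounded sets, from $C^\theta$ to $B^{\theta'-1}_{\infty,\infty}\subset H^{-1/2}_{\rm loc}$. Every solution belongs to $C^{1/2}([0,T];L^\infty)$, with a norm controlled by its norm in $L^\infty(0,T;C^\theta)$. Also, $\nr{J(f)}_{L^p}\le C(\nr f_{L^\infty})\nr f_{B^{1/2}_{p,\infty}}$.
\end{lemma}
\begin{proof}
Since $|\Phi'(a)-1|\les\min\{1,a^2\}$, two functions $f,f'$ bounded by $M$ satisfy
$$
|J(f)-J(f')|\le C(M)\int\frac{|\delta_h(f-f')|}{|h|^d\jb h^2}\dd h .
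$$
This gives the $L^p$ bound and the continuity of $J$ from $C^\theta$ to $L^\infty$. Taking $f'=f(\cdot+a)$ and using $|\delta_h\delta_af|\le2[f]_\theta\min\{|a|,|h|\}^\theta$, we see that $J(f)$ is bounded in every H\"older space of exponent less than $\theta$. The first claim follows by interpolation. For a solution and $j\ge0$, we deduce that $\nr{\partial_tS_jf}_{L^\infty}=O(2^{j/2})$, while $\nr{f-S_jf}_{L^\infty}=O(2^{-j/2})$. This gives the regularity in time.
\end{proof}

\subsection{Classical solutions}
We call \emph{classical} a solution in $L^\infty(0,T;H^{d+5})$. It then belongs to $C^0([0,T];H^{d+4})\subset C^0([0,T];C^3_b)$. The next statement is a special case of \cite[Theorem~2.4]{NP} and of the remark which follows it. The Rayleigh--Taylor condition assumed there is automatic for graphs when the viscosities are equal.

\begin{proposition}[from~\cite{NP}]\label{P:NP}
Every $f_0\in H^{d+5}(\R^d)$ generates a unique classical solution, on a time interval depending only on a bound for $\nr{f_0}_{H^{d+5}}$. Its $L^2$ norm is non-increasing. Solutions which are bounded in $H^{d+5}$ depend in a Lipschitz way on their data for the $H^{d+4}$ norm.
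\end{proposition}

\section{Regular interfaces}\label{S:3}

For $Q,\eta\in\R^d$ put $|\eta|_Q=(|\eta|^2+(Q\cdot\eta)^2)^{1/2}$. Then
\begin{equation}\label{tri}
\big||\eta|_Q-|\eta|_P\big|\le|(Q-P)\cdot\eta|,\qquad \jb Q=\sup_{|\eta|=1}|\eta|_Q .
\end{equation}
Given $f\in C^2_b$ and $t>0$, we write
$$
|\eta|_x=|\eta|_{\nabla f(x)},\qquad L(x)=\jb{\nabla f(x)},\qquad r(x)=\frac t{L(x)} .
$$
The ellipsoid $\{|h|_x\le\rho\}$ has volume $\sim\rho^d/L(x)$. For $\rho=r(x)$, it is the region over which \eqref{symbol} diffuses in time $t$. With these notations,
$$
\kappa_f(x)=\sup_{\eta,\eta'\ne0}\frac{|\nabla^2f(x)[\eta,\eta']|}{L(x)|\eta|_x|\eta'|_x}.
$$

\begin{definition}
A function $f\in C^2_b$ is $(\eps,t)$-regular if $\nr f_{Z_t}\le\eps$ and $t\nr{\kappa_f}_{L^\infty}\le\eps$.
\end{definition}

\begin{remark}\label{R:small}
Since $2^j\nr{\Delta_jf}_{L^\infty}\les\min\{1,2^{-j}\}\nr f_{C^2_b}$, any $f\in C^2_b$ is $(\eps,t)$-regular when $t$ is small in terms of $\eps$ and $\nr f_{C^2_b}$.
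\end{remark}

\begin{lemma}\label{L:geo}
Let $f$ be $(\eps,t)$-regular and $x,h,\eta\in\R^d$. Put $r=r(x)$, $\varrho=|h|_x/r$ and $\ell=\ell(|h|/r)$. Then
\begin{gather}
|\delta_h\nabla f(x)\cdot\eta|\les\eps\min\{1,\varrho\}\big(|\eta|_x+\ell^2|\eta|\big),\label{G1}\\
\ell^{-2}|\eta|_x\les|\eta|_{x+h}\les\ell^2|\eta|_x,\qquad \ell^{-2}L(x)\les L(x+h)\les\ell^2L(x),\label{G2}\\
|\delta_hf(x)-h\cdot\nabla f(x)|\les\eps\min\{1,\varrho\}\big(R+\ell^2|h|\big),\qquad \ell^{-2}|h|_x\les R\les\ell^2|h|_x.\label{G3}
\end{gather}
Moreover,
\begin{equation}\label{G4}
\nr{\nabla f}_{L^\infty}\le C(\nr f_{L^\infty})\,\ell(1/t)^2 .
\end{equation}
\end{lemma}
\begin{proof}
\emph{Step 1: the case $\varrho\le1$.} Let $\tau\in[0,1]$. As long as $|\delta_{\tau h}\nabla f(x)\cdot\eta|\le\frac12|\eta|_x$ for all $\eta$, \eqref{tri} gives $|\cdot|_{x+\tau h}\le\frac32|\cdot|_x$ and $L(x+\tau h)\le\frac32L(x)$. The curvature bound then gives $|\nabla^2f(x+\tau h)[h,\eta]|\le4\eps\varrho|\eta|_x$. By continuity in $\tau$,
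\begin{equation}\label{G0}
|\delta_h\nabla f(x)\cdot\eta|\le4\eps\varrho|\eta|_x\quad\text{if }\varrho\le1 .
\end{equation}

\emph{Step 2: averaged slopes.} Let $P(x)=\nabla S_jf(x)$, where $2^{-j}\le r(x)<2^{1-j}$. Since $r\le t$, we have $\nr{f-S_jf}_{L^\infty}\les\eps r$ and $\nr{\nabla^2S_jf}_{L^\infty}\les\eps/r$. Thus $|\delta_\eta f(x)-P(x)\cdot\eta|\les\eps r$ for $|\eta|\le r$. By \eqref{G0}, the same holds with $\nabla f(x)$ in place of $P(x)$ when $|\eta|_x\le r$. By homogeneity, for all $\eta$,
\begin{equation}\label{GP}
|(P(x)-\nabla f(x))\cdot\eta|\les\eps|\eta|_x,\qquad\text{hence}\quad|\eta|_{P(x)}\sim|\eta|_x,\quad \jb{P(x)}\sim L(x).
\end{equation}
Let $x'=x+h$. We pass from $P(x)$ to $P(x')$ by changing first the point and then the scale:
$$
|P(x')-P(x)|\les\eps\sum_{i\le j}\min\{1,2^i|h|\}\,\ell(2^{-i}/t)+\eps\Big(1+\Big|\log\frac{r(x')}{r(x)}\Big|\Big).
$$
The sum is $O(\ell^2)$. By \eqref{GP}, the logarithm is at most $C+|P(x')-P(x)|$ in absolute value. As $\eps$ is small, $|P(x')-P(x)|\les\eps\ell^2$. Combining this with \eqref{tri}, and with \eqref{GP} at $x$ and $x'$, we obtain \eqref{G2}, and \eqref{G1} for $\varrho\ge1$.

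\emph{Step 3.} Integrating \eqref{G1} gives the first bound in \eqref{G3} with $|h|_x$ in place of $R$. Since $\big|R-|h|_x\big|\le|\delta_hf-h\cdot\nabla f|$, we get $|h|_x\les R+\ell^2|h|$, and \eqref{G3} follows. Taking for $h$ a unit vector parallel to $\nabla f(x)$, we find $L(x)\les\ell(L(x)/t)^2(1+\nr f_{L^\infty})$, which implies \eqref{G4}.
\end{proof}

\begin{remark}\label{R:sym}
Let $x'=x+h$ and $\varrho'=|h|_{x'}/r(x')$. By \eqref{G2}, the quantities $L(x')$, $|h|_{x'}$, $\varrho'$ agree with $L(x)$, $|h|_x$, $\varrho$ up to powers of $\ell(\varrho)$. In particular $\ell(\varrho')\sim\ell(\varrho)$.
\end{remark}

The next lemma interpolates between the two hypotheses on $f$. What matters is that the total exponent $5/4$ exceeds $1$, although the increment $a$ is measured in the Euclidean norm.

\begin{lemma}\label{L:mixed}
Let $f$ be $(\eps,t)$-regular and $r=r(x)$. If $|a|\le\nu r$ and $|h|_x=\varrho r$, then for every $n$,
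$$
|\delta_a\delta_hf(x)|\le C_n\,\eps r\,(\nu\varrho)^{5/8}\,\ell(\nu+\varrho)^{-n}.
$$
\end{lemma}
\begin{proof}
Let $m=\min\{\nu,\varrho\}$ and $M=\max\{\nu,\varrho\}$. Since $|h|\le\varrho r$ and $r\le t$,
\begin{equation}\label{zyg}
\begin{aligned}
|\delta_a\delta_hf|&\les\eps\sum_i2^{-i}\min\{1,2^irm\}\min\{1,2^irM\}\,\ell(2^{-i}/r)\\
&\les\eps r\,m\,\ell(M/m)\,\ell(M).
\end{aligned}
\end{equation}
If $M\ge1$, this suffices because $m\,\ell(M/m)\les m^{5/8}M^{3/8}$. If $\nu^{1/2}\le\varrho\le1$, it suffices because $\nu\ell(1/\nu)\les\nu^{15/16}\le(\nu\varrho)^{5/8}$.

There remains the case $\varrho\le\nu^{1/2}\le1$. Consider $u(\tau)=\delta_af(x+\tau h)$ for $0\le\tau\le\tau_0=\nu^{1/2}/\varrho$. The points involved lie within Euclidean distance $2r$ of $x$, so \eqref{G2} and the curvature bound give $|u''|\les\eps r\varrho^2$. By \eqref{zyg}, $|u(\tau_0)-u(0)|\les\eps r\nu\ell(1/\nu)$. Therefore
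$$
|u(1)-u(0)|\le\frac{|u(\tau_0)-u(0)|}{\tau_0}+\tau_0\sup|u''|\les\eps r\varrho\,\nu^{1/2}\ell(1/\nu)\le\eps r\varrho^{5/8}\nu^{11/16}\ell(1/\nu),
$$
which is $\les\eps r(\nu\varrho)^{5/8}$.
\end{proof}

\section{The linearized equation}\label{S:4}

In this section $f$ is a classical solution on $[0,T]$ such that
\begin{equation}\label{H}
f(t)\text{ is $(\eps,t)$-regular for every }t\in(0,T].
\end{equation}

\subsection{Adapted coordinates}
Fix $t\in(0,T]$ and $x\in\R^d$. Let $L$, $r$, $|\cdot|_x$ refer to $f(t)$ at $x$, and put
$$
Q=\nabla f(t,x),\qquad A=(I+Q\otimes Q)^{-1/2},\qquad\ve=AQ .
$$
Then $|Ay|_x=|y|$, $\det A=1/L$ and $|y|/L\le|Ay|\le|y|$. Let $X$ solve $\dot X(\tau)=U(\tau,X(\tau))$ with $X(t)=x$. For a function $v$ of time and space and $0\le s\le1$, we set
$$
\tilde v(s,y)=v\big(st,X(st)+rAy\big).
$$
The deviation of the interface from the tangent plane is
$$
g(s,y)=\frac{\tilde f(s,y)-\tilde f(s,0)}r-\ve\cdot y .
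$$
We write $|\cdot|_{s,y}$ and $L_{s,y}$ for the quantities attached to $f(st)$ at the point $X(st)+rAy$. Define
$$
\Lambda(h,z)=\big(|Ah|^2+(\ve\cdot h+z)^2\big)^{1/2},\qquad \Gamma(h,z)=c_d\frac{(h,z)}{\Lambda(h,z)^{d+1}}\in\R^{d+1}.
$$
Thus $\Lambda(h,0)=|h|$, and $r\Lambda(h,\delta_hg)$ is the length of a chord of the interface. With $h=y'-y$, and omitting the variable $s$, let
$$
\mathbf K(y,y')=\Gamma(h,\delta_hg(y))-\Gamma(h,0),\qquad\mathbf V(y)=\pv\int\mathbf K(y,y+h)\dd h .
$$
Write $\mathbf K=(K,K_{d+1})$ and $\mathbf V=(V,V_{d+1})$. A change of variables in \eqref{UW} gives $\tilde U=L^{-1}AV$ and $\tilde W=L^{-1}(\ve\cdot V+V_{d+1})$. Since $t=Lr$, the trajectories of $U$ become the solutions of $\dot y=V(y)-V(0)$, and
\begin{equation}\label{eqg}
\partial_sg=V_{d+1}(y)-V_{d+1}(0)-\big(V(y)-V(0)\big)\cdot\nabla g .
\end{equation}

We write $a\lea b$ if $a\le Cs^{-C\eps}\ell(\lambda/s)^Cb$, where $\lambda$ is one plus the sum of the lengths ($|y|$, $|h|$, and later $\sigma$) which occur in the inequality. The relation $a\approx b$ means $a\lea b\lea a$. We also put $\omega(\rho)=\min\{1,\rho\}^{3/4}$ and note that
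\begin{equation}\label{om}
\omega(\rho/s)\le2\,\omega(1-s+\rho).
\end{equation}

\begin{lemma}\label{L:frame}
For $0<s\le1$ and $y'=y+h$,
\begin{gather}
|A\eta|_{s,y}\approx|\eta|,\qquad L_{s,y}\approx L,\qquad\Lambda(h,\delta_hg(y))\approx|h|,\label{F1}\\
|\nabla g(s,y)|\lea\eps\,\omega(1-s+|y|),\qquad|\nabla^2g(s,y)|\lea\eps/s,\label{F2}
\end{gather}
and
\begin{align}
|\mathbf K|+|h||\nabla_{y,y'}\mathbf K|&\lea\eps\,\omega(1-s+|y|+|h|)\,|h|^{-d},\label{K1}\\
|\nabla_{y'}^2\mathbf K|&\lea\eps\,\big(\omega(1-s+|y|+|h|)+|h|/s\big)|h|^{-d-2},\label{K2}\\
|\mathbf K(y,y+h)+\mathbf K(y,y-h)|&\lea\eps\,\omega(|h|/s)\,|h|^{-d},\label{K3}\\
|\mathbf V(y)-\mathbf V(0)|&\lea\eps\,\omega(1-s+|y|).\label{K4}
\end{align}
\end{lemma}
\begin{proof}
\emph{Step 1: at a given time $s$, \eqref{F1} and \eqref{F2} imply the other bounds.} Let $z,z'$ be among $0$, $\delta_hg(y)$ and $-\delta_{-h}g(y)$. Then $|z|\lea|h|$ and $\Lambda(h,z)\approx|h|$. The derivatives of $\Gamma$ are sums of monomials in $(h,z)$, with bounded coefficients, divided by powers of $\Lambda$. Since $\Lambda$ is $1$-Lipschitz in $z$, we get for $n\le2$
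$$
|\nabla^n\Gamma(h,z)|\lea|h|^{-d-n},\qquad|\nabla^n\Gamma(h,z)-\nabla^n\Gamma(h,z')|\lea|z-z'||h|^{-d-n-1}.
$$
The chain rule gives \eqref{K1} and \eqref{K2}. As $\Gamma$ is odd, the sum in \eqref{K3} equals $\Gamma(h,\delta_hg)-\Gamma(h,-\delta_{-h}g)$. By \eqref{F2}, $|\delta_hg+\delta_{-h}g|\lea\eps|h|\min\{1,|h|/s\}$, whence \eqref{K3}.

To prove \eqref{K4}, let $\rho=2|y|$. From the integrals defining $\mathbf V(y)$ and $\mathbf V(0)$, remove the balls of radius $\rho$ centered at $y$ and $0$ respectively. By \eqref{K3} and \eqref{om}, they contribute $\lea\eps\,\omega(1-s+\rho)$. By \eqref{K1}, replacing the first ball by the second costs no more. What is left is
$$
\Big|\int_{|y'|\ge\rho}\big(\mathbf K(y,y')-\mathbf K(0,y')\big)\dd y'\Big|\lea\eps\rho\int_\rho^\infty\omega(1-s+u)\Big(\frac u\rho\Big)^{1/8}\frac{\dd u}{u^2},
$$
where the power $1/8$ absorbs the logarithms of $u/\rho$. Since $\omega(1-s+u)\le(u/\rho)^{3/4}\omega(1-s+\rho)$, we obtain \eqref{K4}.

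\emph{Step 2: reduction to $y=0$.} Suppose that
\begin{equation}\label{F0}
|A\eta|_{s,0}\approx|\eta|\quad\text{for all }\eta,\qquad|\nabla g(s,0)|\lea\eps\,\omega(1-s).
\end{equation}
Then $L_{s,0}\approx L$ by \eqref{tri}, so the length $st/L_{s,0}$ is $\approx sr$. Apply Lemma~\ref{L:geo} to $f(st)$. The bounds \eqref{G2} and \eqref{G3} give \eqref{F1}, and the curvature bound then gives $|\nabla^2g|\lea\eps/s$. By \eqref{G1}, $|\nabla g(s,y)-\nabla g(s,0)|\lea\eps\min\{1,|y|/s\}$, and \eqref{F2} follows from \eqref{om}. Since \eqref{F0} is trivial for $s=1$, the lemma holds for $s=1$, at every base point $(t,x)$.

\emph{Step 3: proof of \eqref{F0}.} By \eqref{eqg} and the case $s=1$, we have $|\partial_sg(1,y)|\les\eps|y|^{3/4}$ for $|y|\le1$. Use this at the base point $(\tau,X(\tau))$, where $\tau=st$. With $r_\tau=\tau/L_{s,0}$, it reads
\begin{equation}\label{dt}
\Big|\frac{\mathrm d}{\mathrm d\tau}\,\delta_hf(\tau,X(\tau))\Big|\les\frac{\eps r_\tau}{\tau}\Big(\frac{|h|_{s,0}}{r_\tau}\Big)^{3/4}\quad\text{if }|h|_{s,0}\le r_\tau .
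\end{equation}
Let $s_0\ge1/2$ be such that $|\nabla g(s,0)|\le1/2$ on $[s_0,1]$. On this interval, $|\cdot|_{s,0}/|\cdot|_x$ lies in $[\frac12,\frac32]$ and $r_\tau/r$ lies in $[\frac13,2]$. So for $|y|\le1/5$ we have $|\partial_sg|\les\eps|y|^{3/4}$ by \eqref{dt}, and $|\nabla^2g|\les\eps$ by \eqref{G2}. Since $g(s,0)=0$ and $\nabla g(1,0)=0$,
$$
|\nabla g(s,0)\cdot y|\le|g(s,y)-g(1,y)|+C\eps|y|^2\les\eps(1-s)|y|^{3/4}+\eps|y|^2 .
$$
Choosing $|y|=(1-s)/5$ gives $|\nabla g(s,0)|\les\eps(1-s)^{3/4}$. By continuity, this holds on all of $[1/2,1]$.

Now apply this result at the base points $(2^{-n}t,X(2^{-n}t))$. On each dyadic time interval, the linear form $\nabla f(\tau,X(\tau))$ changes by at most $C\eps$ with respect to the current norm. By \eqref{tri}, that norm changes by a factor between $1-C\eps$ and $1+C\eps$. There are $O(\ell(1/s))$ such intervals between $st$ and $t$, and \eqref{F0} follows.
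\end{proof}

\subsection{A Duhamel formula}
Let $v\in C^0([0,T];\R+H^{d+4})$ solve $\partial_tv=\mathcal Lv+\mathcal S$, with $\mathcal S$ bounded. By \eqref{lin},
$$
\partial_s\tilde v=-|D|\tilde v+V(0)\cdot\nabla\tilde v+\dv\pv\int K(y,y')\big(\tilde v(y')-\tilde v(y)\big)\dd y'+t\tilde{\mathcal S}.
$$
Let $\psi$ be smooth with $\nabla^n\psi=O(\jb y^{-d-1-n})$, and set $\varphi(s)=\Pi_{1-s}*\psi$. We test the equation against $\varphi$. Since $\partial_s\varphi=|D|\varphi$ and $K(y',y)=-K(y,y')$, we get
\begin{equation}\label{Duh}
\int\tilde v(1)\,\psi\dd y=\int\tilde v(0)\,\Pi_1*\psi\dd y+\int_0^1\!\!\int\big(\tilde v\,\mathcal E\varphi+t\tilde{\mathcal S}\varphi\big)\dd y\dd s,
\end{equation}
where
$$
\mathcal E\varphi(y)=\big(V(y)-V(0)\big)\cdot\nabla\varphi(y)+\pv\int K(y,y')\cdot\nabla\varphi(y')\dd y'.
$$
If $\mathcal S=\dv G$, the term $t\tilde{\mathcal S}\varphi$ may be replaced by $-LA^{-1}\tilde G\cdot\nabla\varphi$.

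\begin{lemma}\label{L:E}
Let $\sigma>0$ with $\sigma\ge1-s$, and put $\rho=\sigma+|y|$.

$i)$ If $|\nabla^n\varphi|\les\sigma\rho^{-d-1-n}$ for $n\le2$, then $|\mathcal E\varphi|\lea\eps\,\omega(\rho)\rho^{-d-1}$.

$ii)$ One has $|\mathcal E\partial_i\Pi_\sigma|\lea\eps\,\omega(\rho)(1+\rho^{-1})\rho^{-d-1}$.
\end{lemma}
\begin{proof}
In both cases the first term of $\mathcal E$ is handled by \eqref{K4}.

$i)$ Fix $y$ and write $\varphi=\varphi_1+\varphi_2$ with $\varphi_1(y')=\chi(4(y'-y)/\rho)\varphi(y')$. Then $|\nabla^n\varphi_1|\les\rho^{-d-n}$. The contribution of $\varphi_1$ to the integral is
$$
\int_{|h|\le\rho}K(y,y+h)\cdot\delta_h\nabla\varphi_1(y)\dd h+\nabla\varphi_1(y)\cdot\pv\int_{|h|\le\rho}K(y,y+h)\dd h .
$$
It is $\lea\eps\,\omega(\rho)\rho^{-d-1}$ by \eqref{K1}, \eqref{K3} and \eqref{om}. For $\varphi_2$ we integrate by parts. On its support $|h|\ge\rho/4$, so $|\nabla_{y'}K|\lea\eps\,\omega(|h|)|h|^{-d-1}$. Up to a constant, this bound is largest when $|h|\sim\rho$. We conclude since $\nr{\varphi_2}_{L^1}\les1$.

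$ii)$ If $s\le1/2$, then $\sigma\ge1/2$ and we apply $i)$ to $\sigma\partial_i\Pi_\sigma$. If $s\ge1/2$, we split $\Pi_\sigma$ as above before differentiating. The first piece acquires a factor $\rho^{-1}$. For the second we integrate by parts twice, and \eqref{K2} gives the bound $\eps(\omega(\rho)+\rho)\rho^{-d-2}$. It remains to note that $1\le\omega(\rho)(1+\rho^{-1})$.
\end{proof}

\subsection{Two positive operators}
We now let the base point vary, and define
$$
\mathcal Pv_0(t,x)=\int\Pi_1(y)\,v_0\big(X(0)+rAy\big)\dd y,\qquad\mathcal QF(t,x)=\int_0^1\!\!\int\mathsf q(s,y)\tilde F(s,y)\dd y\dd s,
$$
where $\mathsf q(s,y)=s^{-1/2}\jb y^{1/4}(1-s+|y|)^{-d-3/4}$. With $\rho$ as in Lemma~\ref{L:E} and $\eps$ small,
\begin{equation}\label{toq}
a\lea s^{-1/4}\rho^{-d-3/4}\quad\text{implies}\quad a\les\mathsf q(s,y).
\end{equation}
In particular $|\mathcal E\varphi|\les\eps\mathsf q$ in case $i)$ of that lemma, because $\omega(\rho)\le\rho^{1/4}$.

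\begin{lemma}\label{L:Schur}
For $1\le p\le\infty$,
$$
\nr{\mathcal Pv_0(t)}_{L^p}\les\nr{v_0}_{L^p},\qquad\nr{\mathcal QF(t)}_{L^p}\les\int_0^1\frac{\nr{F(st)}_{L^p}}{s^{1/2}(1-s)^{3/4}}\dd s .
$$
\end{lemma}
\begin{proof}
By a dyadic decomposition in $y$, it suffices to show that for $0\le s<1$ and $\rho\ge1-s$ the operator
$$
F\mapsto\rho^{-d}\int_{|y|\le\rho}F\big(X(st)+rAy\big)\dd y
$$
has norm $\les\ell(\rho)^C$ on $L^p(\mathrm dx)$. This is clear for $p=\infty$, so we consider $p=1$. The kernel at $(x,x')$ equals $L(x)(\rho r(x))^{-d}$ if $x'=X(st)+rAy$ with $|y|\le\rho$, and vanishes otherwise.

Fix $x'$, and let $x^*$ be the position at time $t$ of the trajectory of $U$ through $(st,x')$. In the coordinates attached to $x$, \eqref{K4} shows that this trajectory satisfies $|\dot y(s')|\les(s')^{-1/2}(1+|y(s')|)$. Hence $|y(1)|\les|y(s)|+1-s$. So, on the support of the kernel, $|x^*-x|_x\les\rho r(x)$. By \eqref{G2}, we then have $L(x)\les\ell(\rho)^2L(x^*)$ and $|x-x^*|_{x^*}\les\ell(\rho)^4\rho r(x^*)$. The latter condition confines $x$ to a set of volume $\les\ell(\rho)^{4d}(\rho r(x^*))^d/L(x^*)$. The integral of the kernel in $x$ is therefore $\les\ell(\rho)^C$.
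\end{proof}

\subsection{Estimate of the curvature}

\begin{proposition}\label{P:curv}
Under \eqref{H}, one has $t\nr{\kappa_{f(t)}}_{L^\infty}\les\nr{f(0)}_{Z_t}+\eps^2$.
\end{proposition}
\begin{proof}
The number $t\kappa_{f(t)}(x)$ is the operator norm of $\nabla^2g(1,0)$. The function $v=(A\nabla f-\ve)_n$ solves $\partial_tv=\mathcal Lv$, and $\tilde v=\partial_ng$. We apply \eqref{Duh} with $\psi=-\partial_i\Pi_\mu$ and let $\mu\to0$. The left-hand side tends to $\partial_i\partial_ng(1,0)$. The first term on the right tends to $r^{-1}\int\tilde f(0)\,\partial_i\partial_n\Pi_1\dd y$. As $r\le t$, this is bounded by
$$
\frac Cr\sum_j\min\{1,(2^jr)^2\}\nr{\Delta_jf(0)}_{L^\infty}\les\nr{f(0)}_{Z_t}.
$$
By \eqref{F2} and Lemma~\ref{L:E}, the last term is bounded, uniformly in $\mu\le1$, by
$$
C\eps^2\int_0^1s^{-1/2}\int\ell(\rho)^C\omega(\rho)^2(1+\rho^{-1})\rho^{-d-1}\dd y\dd s\les\eps^2\int_0^1\frac{\dd s}{\sqrt{s(1-s)}}.\qedhere
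$$
\end{proof}

\section{Paralinearization of the Muskat equation}\label{S:5}

We now show that each dyadic block solves the linearized equation, up to the divergence of a small flux. For an integer $m\ge2$, put $w_m(n)=\min\{2^{n/2},2^{mn}\}$.

\begin{proposition}\label{P:para}
Let $f\in H^{d+4}$ be $(\eps,t)$-regular. Then $\Delta_jN(f)=\mathcal L\Delta_jf+\dv G_j$, and for every $m\ge2$ there are functions $F_j$ such that, for $1\le p\le\infty$,
$$
L(x)|G_j(x)|_x\le C_m\,\eps\,\big(2^jr(x)\big)^{-1/4}F_j(x),\qquad\nr{F_j}_{L^p}\le\sum_kw_m(k-j)\nr{\Delta_kf}_{L^p}.
$$
\end{proposition}
\begin{proof}
In this proof the constants may depend on $m$, but the smallness required of $\eps$ does not. Let $\Phi_h(z)=|h|^{-d}\Phi(z/|h|)$, so that $\Phi_h'(z)=(|h|^2+z^2)^{-(d+1)/2}$, and let $u=\delta_hf$. By \eqref{div}, we may take
$$
G_j(x)=c_d\int h\,\big[\Delta_j(\Phi_h(u))(x)-\Phi_h'(u(x))\Delta_ju(x)\big]\dd h .
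$$
Fix $x$ and $h$. Following Meyer~\cite{Mey}, write $\Phi_h(u)=\sum_k(\Phi_h(S_ku)-\Phi_h(S_{k-1}u))$. The bracket becomes $\sum_k\Delta_j(M_k\Delta_ku)(x)$, where
$$
M_k=\int_0^1\big(\Phi_h'(u_{k,\tau})-\Phi_h'(u(x))\big)\dd\tau,\qquad u_{k,\tau}=S_{k-1}u+\tau\Delta_ku .
$$

\emph{Step 1: estimate of $M_k$ at a point $x+a$.} Put $r=r(x)$, $\varrho=|h|_x/r$, $\nu=(|a|+2^{-k})/r$, $\ell=\ell(\nu+\varrho)$ and $\gamma_k(b)=2^{kd}\jb{2^kb}^{-d-2}$. The function $u_{k,\tau}$ is the convolution of $u$ with a kernel of integral one which is $O(\gamma_k)$. Writing $u$ as an integral of $h\cdot\nabla f$, we deduce from \eqref{G1} that every $z$ between $u(x)$ and $u_{k,\tau}(x+a)$ satisfies
$$
|z-h\cdot\nabla f(x)|\le C(d)\,\eps\big(|h|_x+\ell^2|h|\big).
$$
As in the proof of \eqref{G3}, this implies $|h|_x\les\ell^2(|h|^2+z^2)^{1/2}$. Hence
\begin{equation}\label{Phin}
|\Phi_h^{(n)}(z)|\les\ell^C|h|_x^{-d-n}\qquad(1\le n\le m+2).
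\end{equation}
The derivatives of the convolution kernel have mean zero, so
\begin{align*}
Y&:=|u_{k,\tau}(x+a)-u(x)|+\sum_{n=1}^{m+1}2^{-kn}|\nabla^nu_{k,\tau}(x+a)|\\
&\les\int\gamma_k(b)\,|\delta_{a+b}\delta_hf(x)|\dd b .
\end{align*}
By \eqref{G1}, $Y\les\ell^2|h|_x$. By Lemma~\ref{L:mixed}, $Y\les\eps r(\nu\varrho)^{5/8}\ell^{-n'}$ for any fixed $n'$. The chain rule, \eqref{Phin} and the first of these bounds give $2^{-kn}|\nabla^nM_k|\les\ell^C|h|_x^{-d-2}\sup_\tau Y$ for $n\le m+1$. The second bound then yields, with $n_0$ as large as we please,
\begin{equation}\label{Mk}
2^{-kn}|\nabla^nM_k(x+a)|\les\eps\,r^{-1/4}\,(|a|+2^{-k})^{5/8}\,|h|_x^{-d-11/8}\,\ell(\varrho)^{-n_0}.
\end{equation}

\emph{Step 2: summation.} Let $f_k=\gamma_k*|\Delta_kf|$. For $n\le m+1$,
$$
2^{-kn}|\nabla^n\Delta_ku|\les\min\{1,2^k|h|_x\}\big(f_k+f_k(\cdot+h)\big).
$$
When $k\le j$, we integrate by parts $m+1$ times in the convolution defining $\Delta_j$, which gains $2^{-(m+1)(j-k)}$. We also use $(|a|+2^{-k})^{5/8}\les2^{-5j/8}2^{(j-k)_+}\jb{2^ja}$. Multiplying by $L(x)|h|_x$ and integrating in $h$, we arrive at
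$$
L(x)|G_j(x)|_x\les\eps(2^jr)^{-1/4}\sum_k2^{-m(j-k)_+}2^{\frac38(k-j)}\int\Theta_k(x,x')\big(f_{j,k}(x)+f_{j,k}(x')\big)\dd x',
$$
where $f_{j,k}=(\jb{2^j\cdot}\gamma_j)*f_k$ and
$$
\Theta_k(x,x+h)=2^{kd}L(x)\,\frac{\min\{1,2^k|h|_x\}}{(2^k|h|_x)^{d+3/8}}\,\ell(\varrho)^{-n_0}.
$$
Clearly $\int\Theta_k\dd x'\les1$, even without the last factor. By Remark~\ref{R:sym}, we also have $\int\Theta_k\dd x\les1$ if $n_0$ is large. Since $\nr{f_{j,k}}_{L^p}\les\nr{\Delta_kf}_{L^p}$, Schur's test completes the proof.
\end{proof}

\section{Proof of the well-posedness results}\label{S:6}

\subsection{The main estimate}
For a sequence $a=(a_j(t))_{j\in\mathbb Z}$ of non-negative functions of time, set
$$
(\mathcal W_ma)_j(t)=\int_0^1\sum_kw_m(k-j)\,a_k(st)\,\frac{\dd s}{s^{1/2}(1-s)^{3/4}} .
$$

\begin{proposition}\label{P:main}
Let $f$ be a classical solution with data $f_0$ satisfying \eqref{H}. Put $a_j(t)=\nr{\Delta_jf(t)}_{L^p}$ and $a^0_j(t)=\nr{\mathcal P\Delta_jf_0(t)}_{L^p}$. Then, for every $m\ge2$,
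\begin{equation}\label{ineq}
a\le a^0+C_m\eps\,\mathcal W_ma .
\end{equation}
\end{proposition}
\begin{proof}
Fix $(t,x)$ and let $\mu=(2^jr)^{-1}$. Apply \eqref{Duh} with $v=\Delta_jf$, $\mathcal S=\dv G_j$ and $\hat\psi(\xi)=\chi(\mu\xi/2)$. The spectrum of $\tilde v(s)$ lies in $\{|\xi|\le2/\mu\}$. So the left-hand side is $\Delta_jf(t,x)$, and the first term on the right is $\mathcal P\Delta_jf_0(t,x)$.

The function $\varphi=\Pi_{1-s}*\psi$ satisfies the hypothesis of Lemma~\ref{L:E}\,$i)$ with $\sigma=1-s+\mu$. Hence $|\mathcal E\varphi|\les\eps\mathsf q$. By Proposition~\ref{P:para} at time $st$ and \eqref{F1}, we have $|LA^{-1}\tilde G_j|\lea C_m\eps(\mu/s)^{1/4}\tilde F_j$. Since $\mu^{1/4}|\nabla\varphi|\les\rho^{-d-3/4}$, \eqref{toq} gives
$$
|\Delta_jf|\le|\mathcal P\Delta_jf_0|+C_m\eps\,\mathcal Q\big(|\Delta_jf|+F_j\big).
$$
We conclude by Lemma~\ref{L:Schur}.
\end{proof}

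The operator $\mathcal W_m$ is bounded for each of the norms
\begin{equation}\label{norms}
\sup_{j,t}\,t^\beta2^{j\alpha}a_j(t),\qquad0\le\beta\le1/4,\quad1\le\alpha\le m-1 .
\end{equation}
Suppose that $\nabla f\in L^\infty_tL^p_x$, so that this norm of $a$ is finite for $(\beta,\alpha)=(0,1)$. If $\eps$ is small in terms of $m$, we may iterate \eqref{ineq} and obtain
\begin{equation}\label{Neu}
a\le\sum_{n\ge0}(C_m\eps\,\mathcal W_m)^na^0 .
\end{equation}
Take $m=d+7$. The right-hand side of \eqref{env} below, call it $\bar a_j$, satisfies $a^0\les\bar a$ and $\mathcal W_m\bar a\les\bar a$. So for small $\eps$,
\begin{equation}\label{env}
\sup_t\nr{\Delta_jf(t)}_{L^p}\les\sum_k\min\big\{2^{\frac34(k-j)},2^{(d+6)(k-j)}\big\}\nr{\Delta_kf_0}_{L^p}.
\end{equation}

\subsection{Uniform estimates for classical solutions}

\begin{proposition}\label{P:unif}
There is $\eps_1>0$ with the following property. If $f_0\in H^{d+5}$ and $\nr{f_0}_{Z_T}\le\eps_1$, the classical solution exists up to time $T$ and satisfies \eqref{main1}. Two such solutions satisfy \eqref{main2}. If $\nabla f_0\in L^p$, then \eqref{env} holds.
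\end{proposition}
\begin{proof}
\emph{Step 1: continuation.} For $t\le T$ within the lifespan, let
$$
\eps(t)=\sup_{\tau\le t}\big(\nr{f(\tau)}_{Z_T}+\tau\nr{\kappa_{f(\tau)}}_{L^\infty}\big).
$$
This function is continuous, and \eqref{H} holds on $(0,t]$ with $\eps=\eps(t)$. As long as it is small, Proposition~\ref{P:curv} and \eqref{env} with $p=\infty$ give $\eps(t)\le C\nr{f_0}_{Z_T}+C\eps(t)^2$. If $\eps_1$ is small, \eqref{main1} follows by continuity. Then \eqref{env} with $p=2$ bounds $\nr{f(t)}_{\dot H^{d+5}}$, and Proposition~\ref{P:NP} continues the solution up to time $T$.

\emph{Step 2: differences.} We work on a bounded time interval. For $\theta\in[0,1]$, let $f^\theta$ be the solution with data $f_0+\theta v_0$, where $v_0=f_0'-f_0$. Step~1 applies to these solutions. By Proposition~\ref{P:NP}, the map $\theta\mapsto f^\theta$ is Lipschitz with values in $L^\infty_tC^2_b$. Hence $v=(f^{\theta'}-f^\theta)/(\theta'-\theta)$ solves the equation linearized at $f^\theta$, with a source $\mathcal S=O(|\theta'-\theta|)$ in $L^\infty$. Applying \eqref{Duh} with $\psi=\Pi_\mu$ and letting $\mu\to0$, we get
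$$
|v|\le\mathcal P|v_0|+C\eps_1\mathcal Q|v|+t\nr{\mathcal S}_{L^\infty}.
$$
As $v$ is bounded, we can iterate this inequality. Thus, pointwise,
$$
\limsup_{\theta'\to\theta}|v|\le\sum_{n\ge0}(C\eps_1\mathcal Q)^n\mathcal P|v_0| .
$$
By Lemma~\ref{L:Schur}, the right-hand side has $L^p$ norm $\les\nr{v_0}_{L^p}$ at each time. Integrating in $\theta$ gives \eqref{main2}.

Applying \eqref{main2} to translates of $f$ gives $\nr{\nabla f(t)}_{L^p}\les\nr{\nabla f_0}_{L^p}$, whence the last claim.
\end{proof}

\subsection{Higher regularity}

\begin{proposition}\label{P:smooth}
Let $f$ be a classical solution bounded by $M$ in $C^2_b$ on $[0,T]$. For all $n$ and $t_0>0$, it is bounded in $C^n_b$ on $[t_0,T]$ by a constant depending only on $d,M,n,t_0$.
\end{proposition}
\begin{proof}
Let $\alpha\ge2$ and fix $m\ge\alpha+2$. By Remark~\ref{R:small}, there is $T_1=T_1(M,m)$ such that \eqref{H} holds up to time $T_1$, with $\eps$ so small that $C_m\eps\mathcal W_m$ has norm at most $1/2$ for all the norms \eqref{norms}. The spectrum of $y\mapsto\Delta_jf_0(X(0)+rAy)$ lies in $\{|\xi|\ge2^{j-1}t/L^2\}$. So, for $p=\infty$,
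$$
a^0_j(t)\le C(M)(2^jt)^{-1/4}\nr{\Delta_jf_0}_{L^\infty}.
$$
We use \eqref{Neu} and the norm \eqref{norms} with exponents $(1/4,\alpha+1/4)$. This gives
$$
t^{1/4}\nr{f(t)}_{\dot B^{\alpha+1/4}_{\infty,\infty}}\le C(M)\nr{f_0}_{\dot B^\alpha_{\infty,\infty}}\quad\text{for }t\le T_1 .
$$
The same holds starting from any initial time, and we conclude by induction on $\alpha$.
\end{proof}

\subsection{A weak-strong estimate}
For $x_0\in\R^d$ let $w=\chi(\cdot-x_0)^2$, and put $\nr v_{\rm ul}^2=\sup_{x_0}\int wv^2\dd x$.

\begin{proposition}\label{P:ws}
Let $f$ be $(\eps,t)$-regular and $v\in C^\theta$ with $\theta>1/2$. If $\nr f_{L^\infty}+\nr v_{L^\infty}\le M$, then
$$
\big\langle N(f+v)-N(f),wv\big\rangle\le\Big(\frac{C\eps}t+C(M)\,\ell(1/t)^2\Big)\nr v_{\rm ul}^2,
$$
where the first constant depends only on $d$.
\end{proposition}
\begin{proof}
By Lemma~\ref{L:weak} and mollification, we may assume that $v$ is smooth.

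\emph{Step 1: an identity.} Let $h=x'-x$, $\hat h=h/|h|$, $a=\delta_hf(x)/|h|$ and $b=\delta_hv(x)/|h|$. Define
$$
H(a,b)=\int_0^b\big(\Phi(a+\beta)-\Phi(a)\big)\dd\beta,\qquad\mathcal D=bH_b-H=\int_0^b\beta\,\Phi'(a+\beta)\dd\beta\ge0 .
$$
By \eqref{div}, the quantity to be estimated is $-c_d\iint|h|^{1-d}H_b\,\hat h\cdot\nabla(wv)(x)\dd x\dd x'$, where $x'$ runs over balls of radius tending to infinity. Since $h\cdot\nabla_xb=b-\hat h\cdot\nabla v$, and likewise for $a$,
$$
H_b\,\hat h\cdot\nabla v=bH_b+H_a\,(a-\hat h\cdot\nabla f)-h\cdot\nabla_xH .
$$
We integrate the last term by parts, using $\dv_x(|h|^{1-d}h)=-|h|^{1-d}$. The quantity becomes
$$
-c_d\iint|h|^{1-d}\big(w\mathcal D+E_1+E_2\big)\dd x\dd x',
$$
where, with $w$, $\nabla w$ and $\nabla f$ evaluated at $x$,
$$
E_1=wH_a\,(a-\hat h\cdot\nabla f),\qquad E_2=\hat h\cdot\nabla w\,\big(v(x)H_b+|h|H\big).
$$
We split $E_1$ and $E_2$ by means of $\chi(h)$ and $1-\chi(h)$.

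\emph{Step 2: the term $E_2$.} As $0\le\Phi'\le1$, we have $|H|\le|bH_b|$ and $H_b^2\le2\mathcal D$. Since $|\nabla w|\les\sqrt w$,
$$
|E_2|\le\tfrac12w\mathcal D+C\big(v(x)^2+v(x')^2\big)\mathbf 1_{|x-x_0|\le2}.
$$
This handles the part $\chi(h)E_2$. For $|h|\ge1$,
$$
v(x)H_b+|h|H=\frac{v(x')^2-v(x)^2}{2|h|}+O\Big(M^2\,\frac{v(x)^2+v(x')^2}{|h|^3}\Big).
$$
The remainder contributes at most $CM^2\nr v^2_{\rm ul}$. In the main term, the integral of the part with $v(x)^2$ vanishes by oddness in $h$. In the part with $v(x')^2$ we integrate by parts in $x$, and get at most $C\int\jb{x'-x_0}^{-d-1}v(x')^2\dd x'\les\nr v_{\rm ul}^2$.

\emph{Step 3: the term $E_1$.} We have $H_a=\int_0^b(\Phi'(a+\beta)-\Phi'(a))\dd\beta$, so $|H_a|\les b^2$. Thus the region $|h|\ge1$ contributes at most $C\nr{\nabla f}_{L^\infty}\nr v_{\rm ul}^2$, and \eqref{G4} applies.

For $|h|\le2$ we need a finer bound. Observe that
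$$
\jb a\,|\Phi'(a+\beta)-\Phi'(a)|\les|\beta|\,\Phi'(a+\beta)+\jb a^{-d}\mathbf 1_{|\beta|\ge\jb a/2},
$$
and that $\mathcal D\gtrsim\jb a^{1-d}$ when $|b|\ge\jb a/2$. By Young's inequality, for $0\le\tau\le1$,
\begin{equation}\label{Ha}
\tau\jb a|H_a|\les\mathcal D+\tau^2b^2\jb a^{-d-1}.
\end{equation}
Take $\tau=\min\{1,\varrho\}$, with the notations of Lemma~\ref{L:geo}. By \eqref{G3}, $|a-\hat h\cdot\nabla f|\les\eps\tau(\jb a+\ell^2)$. If $\jb a\ge\ell^2$, we use \eqref{Ha}. Otherwise $\ell>1$, so $\tau=1$, and we use $|H_a|\les b^2\le\ell^{2d+2}b^2\jb a^{-d-1}$. In both cases, as $R=|h|\jb a\gtrsim\ell^{-2}|h|_x$,
$$
|h|^{1-d}|E_1|\les\eps w\big(|h|^{1-d}\mathcal D+\Theta(x,x')(\delta_hv)^2\big),\qquad\Theta=\frac{\ell(\varrho)^C\min\{1,\varrho\}^2}{|h|_x^{d+1}} .
$$
The first term is absorbed by the remaining half of $w\mathcal D$. Moreover $\int\Theta\dd x'\les(L(x)r(x))^{-1}=1/t$, and $\int\Theta\dd x\les1/t$ by Remark~\ref{R:sym}. So the second term contributes at most $C\eps t^{-1}\nr v^2_{\rm ul}$.
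\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
\emph{Existence.} Let $f_0^n=\chi(\cdot/n)S_nf_0\in C_c^\infty$. The commutator $[\Delta_k,\chi(\cdot/n)]$ has norm $O(2^{-k}/n)$ on $L^p$, so
\begin{equation}\label{app}
\nr{\Delta_kf_0^n}_{L^p}\les\nr{\Delta_kf_0}_{L^p}+n^{-1}2^{-k}\nr{f_0}_{L^p}.
\end{equation}
If $\eps_0$ is small and $n$ is large, Proposition~\ref{P:unif} provides classical solutions $f^n$ up to time $T$. By \eqref{main1}, and \eqref{main2} with $f'=0$, they are bounded in $L^\infty_tC^{3/4}$. They are equicontinuous in time by Lemma~\ref{L:weak}. For $t\ge t_0>0$ they are bounded in $C^2_b$ by \eqref{main1} and \eqref{G4}, hence in every $C^k_b$ by Proposition~\ref{P:smooth}.

A subsequence therefore converges locally uniformly. By dominated convergence in \eqref{div}, the limit $f$ is a solution with data $f_0$. It is smooth for $t>0$, and it inherits \eqref{main1}. The bound \eqref{main2} passes to the limit by Fatou's lemma. In view of \eqref{app}, so does \eqref{env} whenever $f_0\in L^p$.

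\emph{Uniqueness.} Let $f+v$ be another solution with the same data. By Lemma~\ref{L:weak}, $v\in L^2_tH^{1/2}_{\rm loc}$ and $\partial_tv\in L^2_tH^{-1/2}_{\rm loc}$, so that
\begin{equation}\label{energy}
\frac{\mathrm d}{\mathrm dt}\int wv^2\dd x=2\langle\partial_tv,wv\rangle .
\end{equation}
Since $f(t)$ is $(C\eps_0,t)$-regular and $\ell(1/t)^2$ is integrable near $0$, Proposition~\ref{P:ws} and Gronwall's lemma give
$$
\nr{v(t)}^2_{\rm ul}\le C(M,t)\,(t/t_0)^{C\eps_0}\nr{v(t_0)}_{\rm ul}^2\qquad(0<t_0\le t).
$$
By Lemma~\ref{L:weak}, $\nr{v(t_0)}^2_{\rm ul}=O(t_0)$. If $C\eps_0<1$, letting $t_0\to0$ shows that $v=0$.
\end{proof}

\begin{proof}[Proof of statements $i)$ and $ii)$ of Theorem~\ref{T1}]
By Bernstein's inequality, $B\subset B^1_{\infty,q}$. In case $ii)$, Theorem~\ref{T2} applies with $T=\infty$. In case $i)$, $2^j\nr{\Delta_jf_0}_{L^\infty}\to0$ as $j\to+\infty$, so $\nr{f_0}_{Z_T}\le\eps_0/2$ for some $T>0$. Theorem~\ref{T2} then applies, with this $T$, on a neighborhood of $f_0$ in $B$.

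Let $\alpha=1+d/p\in[1,d+1]$. By \eqref{env}, the sequence $2^{j\alpha}\sup_t\nr{\Delta_jf(t)}_{L^p}$ is dominated by the convolution of $2^{j\alpha}\nr{\Delta_jf_0}_{L^p}$ with a fixed summable sequence. Together with \eqref{main2}, this gives $\nr{f(t)}_B\les\nr{f_0}_B$. If $q<\infty$, it also shows that $\sup_t\nr{f(t)-S_jf(t)}_B\to0$ as $j\to\infty$, uniformly for $f_0$ in a compact set.

On the other hand, $S_jf$ is Lipschitz in time with values in $B$, by \eqref{div} and the $L^p$ bound of Lemma~\ref{L:weak}. It depends continuously on $f_0$, uniformly in time, by \eqref{main2}. The two continuity statements follow.
\end{proof}

\section{Non-existence for $q=\infty$}\label{S:7}

\subsection{Turning in any dimension}
We first adapt the construction of~\cite{CCFGL} to $\R^d$.

\begin{proposition}\label{P:turn}
There is a function $\phi$, which is a classical solution on $[0,T]$ for each $T<1$, such that $\phi(0)$ and all its derivatives are $O(\jb x^{-d-1})$, and $[\phi(t)]_{1/2}\to\infty$ as $t\to1$.
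\end{proposition}
\begin{proof}
Consider parametrized surfaces $z=(z',z_{d+1})=(\alpha,0)+\zeta(\alpha)$, $\alpha\in\R^d$, with $|\delta_hz|\ge c|h|$ for some $c>0$. Put $\jmath=\det\nabla z'$, and consider the equation
\begin{equation}\label{par}
\partial_t\zeta=\mathbf U(\zeta):=c_d\pv\int\frac{\delta_hz(\alpha)}{(\delta_hz\cdot\delta_hz)^{\frac{d+1}2}}\,\jmath(\alpha+h)\dd h .
\end{equation}
Suppose that $\zeta$ is smooth and decaying, and that $\jmath>0$. Then $z'$ is a proper local diffeomorphism of $\R^d$, hence a diffeomorphism, and the surface is a graph. A change of variables shows that $\mathbf U=(U,W)\circ z'$. By \eqref{UW}, this graph then solves \eqref{M}.

\emph{Step 1: a surface with one vertical tangent.} Take
$$
z'=\big(\alpha_1(1-e^{-|\alpha|^2}),\alpha_2,\dots,\alpha_d\big).
$$
This map is injective, $\nabla z'(0)=\mathrm{diag}(0,1,\dots,1)$, and $\jmath=\partial_1z_1\sim\min\{1,|\alpha|^2\}$. Let $z_{d+1}$ be a Schwartz function, odd in $\alpha_1$, with $\partial_1z_{d+1}(0)>0$. Then $z$ is an embedding and $|\delta_hz|\ge c|h|$. Since $\jmath$ vanishes to second order at $0$, we may differentiate there under the integral, written in the variable $\alpha+h$. We get
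$$
\partial_1\mathbf U_1(0)=(d+1)c_d\,\partial_1z_{d+1}(0)\,I,\qquad I=\int\frac{z_1z_{d+1}}{|z|^{d+3}}\,\jmath\dd\alpha .
$$
Choose $z_{d+1}=\alpha_1(n\chi-\chi_1)$, where $\chi_1\ge0$ is a non-zero radial bump function supported in $\{|\alpha|>3\}$. The contribution of $\{|\alpha|>3\}$ to $I$ is negative and independent of $n$. On $\{|\alpha|\le3\}$, the integrand is $O(|\alpha|^{3-d})$ uniformly in $n\ge1$, and it tends to $0$ pointwise as $n\to\infty$. So $I<0$ for large $n$. This remains true after convolving $z_{d+1}$ with a narrow Gaussian. We thus obtain an entire function $\zeta^*$, with Gaussian decay in the real directions, such that $\partial_1\mathbf U_1(\zeta^*)(0)<0$.

\emph{Step 2: the map $\mathbf U$.} Let $Y^n$ be the space of complex-valued $\zeta$ such that $\jb\alpha^{d+1}\zeta\in C^{n+3/4}$. We claim that $\mathbf U$ is bounded from a neighborhood of $\zeta^*$ in $Y^1$ to $Y^0$. Since its pointwise values are holomorphic in $\zeta$, it is then holomorphic, hence Lipschitz on a smaller neighborhood. In this step, constants may depend on $\zeta^*$.

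Near $\zeta^*$ we have $\operatorname{Re}(\delta_hz\cdot\delta_hz)\gtrsim|h|^2$. We split \eqref{par} by means of $\chi(h)$ and $1-\chi(h)$. The first part is bounded in $C^{3/4}$, by the classical H\"older estimate for layer potentials. Indeed, subtract the odd convolution kernel obtained by freezing $\nabla z$ at a given point, taken as the origin. The difference and its gradient in $\alpha$ obey \eqref{K1} and \eqref{K3} with $s=1$ and without logarithms, so the proof of \eqref{K4} applies. On a unit ball, this first part depends only on the restriction of $\zeta$ to the concentric ball of radius $3$, and it vanishes for $\zeta=0$. By the Schwarz lemma it inherits the decay of $\zeta$.

In the second part, replace the fraction by $(h,0)|h|^{-d-1}$. The error is at most $C|h|^{-d-1}(|\zeta(\alpha)|+|\zeta(\alpha+h)|)$. In the main term, write $\jmath=1+\dv\Xi$ with $|\Xi|\les|\zeta|$, which is possible by Piola's identity. The constant $1$ contributes nothing, and we integrate the divergence by parts. We find that the second part and its gradient are bounded by
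$$
C\big(|\zeta|+|\nabla\zeta|+\jb\cdot^{-d-1}*|\zeta|\big)\les\jb\alpha^{-d-1}.
$$
This proves the claim.

\emph{Step 3: solving backward in time.} Let $E_\rho$ be the space of functions holomorphic for $|\operatorname{Im}\alpha|<\rho$ and real on $\R^d$, with norm $\sup_{|b|<\rho}\nr{\zeta(\cdot+ib)}_{Y^1}$. Let $\rho\le\rho_0$ with $\rho_0$ small, and let $\zeta,\bar\zeta$ lie in a small ball of $E_\rho$ around $\zeta^*$. Since $\mathbf U$ commutes with translations, $\mathbf U(\zeta)$ has the holomorphic extension $\alpha+ib\mapsto\mathbf U(\zeta(\cdot+ib))(\alpha)$. Step~2 and Cauchy's estimates give, for $\rho'<\rho$,
$$
\nr{\mathbf U(\zeta)}_{E_{\rho'}}\le\frac C{\rho-\rho'},\qquad\nr{\mathbf U(\zeta)-\mathbf U(\bar\zeta)}_{E_{\rho'}}\le\frac C{\rho-\rho'}\nr{\zeta-\bar\zeta}_{E_\rho}.
$$
Under these two bounds, the Cauchy--Kovalevskaya theorem of Nirenberg and Nishida~\cite{Ni} provides a solution $\zeta\in C^1([-\tau,\tau];E_{\rho_0/2})$ of \eqref{par} with $\zeta(0)=\zeta^*$, for some $\tau>0$.

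At $t=0$, the function $\jmath$ is non-negative, and bounded below by a positive constant outside any neighborhood of $\alpha=0$. Moreover $\partial_t\jmath(0,0)=\partial_1\mathbf U_1(\zeta^*)(0)<0$. After decreasing $\tau$, we thus have $\jmath>0$ for $-\tau\le t<0$. This gives a graph solution with the required smoothness and decay. At $t=0$, along the $\alpha_1$-axis, $|z'|=O(|\alpha_1|^3)$ while $\partial_1z_{d+1}(0)>0$. So the $C^{1/2}$ seminorm tends to infinity as $t\uparrow0$. It remains to translate in time and rescale.
\end{proof}

\subsection{Superposition}
We shall use the following stability property. Let $F\in C^0([0,T];C^2_b)$ satisfy $\partial_tF=N(F)+\mathcal S$, and let $f$ be any solution. By Remark~\ref{R:small}, all the functions $F(t)$ are $(\eps,t_*)$-regular for one fixed $t_*$. Then \eqref{energy}, Proposition~\ref{P:ws} and Gronwall's lemma give
\begin{equation}\label{stab}
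\sup_{t\le T}\nr{f(t)-F(t)}_{\rm ul}\le C\big(\nr{f(0)-F(0)}_{L^\infty}+\nr{\mathcal S}_{L^\infty}\big),
\end{equation}
where $C$ depends only on $T$ and on bounds for $F$ in $C^2_b$ and for $f$ in $L^\infty$.

\begin{proof}[Proof of statement $iii)$ of Theorem~\ref{T1}]
We take
$$
f_0=\sum_{n\ge1}\phi_n(0),\qquad\phi_n(t,x)=\lambda_n\phi\Big(\frac t{\lambda_n},\frac{x-x_n}{\lambda_n}\Big),
$$
where $\lambda_n\le\lambda_{n-1}/2$, $\lambda_0=1$, and the points $x_n$ are at mutual distance at least $1$. By the decay of $\phi(0)$, any such sum is Lipschitz, bounded and integrable. Furthermore,
$$
2^{j(d+1)}\nr{\Delta_jf_0}_{L^1}\le C\sum_n\min\big\{(2^j\lambda_n)^{d+1},(2^j\lambda_n)^{-1}\big\}\le C .
$$
So $f_0\in B^{1+d}_{1,\infty}\subset B^{1+d/p}_{p,\infty}$ for every $p$.

We choose $\lambda_n$, $x_n$ and auxiliary numbers $t_n,\eta_n>0$ by induction, starting from $\eta_0=1$. Let $f^{n-1}$ be the classical solution with data $\sum_{k<n}\phi_k(0)$. Choose $\lambda_n\le\min\{\lambda_{n-1}/2,\eta_{n-1}\}$ smaller than its lifespan, and set $F_n=f^{n-1}+\phi_n$. By Proposition~\ref{P:turn}, there are $t_n<\lambda_n$ and $\rho_n>0$, independent of $x_n$, such that $F_n(t_n)$ has an increment at least $(n+1)\rho_n^{1/2}$ between two points at distance $\rho_n$.

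On $[0,t_n]$, the function $F_n$ is bounded in $C^2_b$ uniformly in $x_n$. Its defect is $\mathcal S_n=N(f^{n-1})+N(\phi_n)-N(F_n)$. A function which is bounded in $C^{1/2}$ and small for $\nr\cdot_{\rm ul}$ is uniformly small. Hence, by \eqref{stab}, there is $\eta_n>0$, independent of $x_n$, with the following property. If $\nr{\mathcal S_n}_{L^\infty}\le\eta_n$, then no solution $f$ on $[0,t_n]$ satisfies both
\begin{equation}\label{contra}
\sup_{t\le t_n}\nr{f(t)}_{C^{1/2}}\le n\quad\text{and}\quad\nr{f(0)-F_n(0)}_{L^\infty}\le2\eta_n\nr{\phi(0)}_{L^\infty}.
\end{equation}
Indeed, such a solution would satisfy $\nr{f(t_n)-F_n(t_n)}_{L^\infty}<\rho_n^{1/2}/2$, and thus $[f(t_n)]_{1/2}>n$.

Finally, $\nr{\mathcal S_n}_{L^\infty}\to0$ as $|x_n|\to\infty$. This follows from \eqref{divJ} by dominated convergence in $h$: for fixed $h$ and every $x$, one of the two functions $f^{n-1}$, $\phi_n$ is small, together with its gradient, at both $x$ and $x+h$. We fix $x_n$ so far away that $\nr{\mathcal S_n}_{L^\infty}\le\eta_n$. This completes the induction.

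Suppose that $f$ is a solution with data $f_0$ on some interval $[0,T]$. For large $n$ we have $t_n\le T$, and the first condition in \eqref{contra} holds. The second holds as well, because $\sum_{k>n}\lambda_k\le2\lambda_{n+1}\le2\eta_n$. This is a contradiction, and Theorem~\ref{T1} is proved.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AMW} H.~Abels, B.-V.~Matioc and C.~Walker, \emph{Well-posedness of the gravity-driven Muskat problem in the critical Besov space $B^{1+1/p}_{p,1}(\R)$}, arXiv:2612.15014.

\bibitem{AL} T.~Alazard and O.~Lazar, \emph{Paralinearization of the Muskat equation and application to the Cauchy problem}, Arch. Ration. Mech. Anal. 237 (2020).

\bibitem{AN} T.~Alazard and Q.-H.~Nguyen, \emph{Endpoint Sobolev theory for the Muskat equation}, Comm. Math. Phys. 397 (2023); arXiv:2010.06915.

\bibitem{AN3} T.~Alazard and Q.-H.~Nguyen, \emph{Quasilinearization of the 3D Muskat equation, and applications to the critical Cauchy problem}, Adv. Math. 399 (2022).

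\bibitem{BP} J.~Bourgain and N.~Pavlovi\'c, \emph{Ill-posedness of the Navier--Stokes equations in a critical space in 3D}, J. Funct. Anal. 255 (2008).

\bibitem{Cam} S.~Cameron, \emph{Global well-posedness for the two-dimensional Muskat problem with slope less than 1}, Anal. PDE 12 (2019).

\bibitem{CCFGL} \'A.~Castro, D.~C\'ordoba, C.~Fefferman, F.~Gancedo and M.~L\'opez-Fern\'andez, \emph{Rayleigh--Taylor breakdown for the Muskat problem with applications to water waves}, Ann. of Math. 175 (2012).

\bibitem{CHN} K.~Chen, R.~Hu and Q.-H.~Nguyen, \emph{Schauder-type estimates and well-posedness for nonlocal quasilinear evolution equations in fluid dynamics}, arXiv:2604.10682.

\bibitem{CN} K.~Chen and Q.-H.~Nguyen, \emph{The Peskin problem with $\dot B^1_{\infty,\infty}$ initial data}, arXiv:2107.13854.

\bibitem{CNX} K.~Chen, Q.-H.~Nguyen and Y.~Xu, \emph{The Muskat problem with $C^1$ data}, Trans. Amer. Math. Soc. 375 (2022).

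\bibitem{CCGS} P.~Constantin, D.~C\'ordoba, F.~Gancedo and R.~M.~Strain, \emph{On the global existence for the Muskat problem}, J. Eur. Math. Soc. 15 (2013).

\bibitem{CG} D.~C\'ordoba and F.~Gancedo, \emph{Contour dynamics of incompressible 3-D fluids in a porous medium with different densities}, Comm. Math. Phys. 273 (2007).

\bibitem{CL} D.~C\'ordoba and O.~Lazar, \emph{Global well-posedness for the 2D stable Muskat problem in $H^{3/2}$}, arXiv:1803.07528.

\bibitem{GL} F.~Gancedo and O.~Lazar, \emph{Global well-posedness for the three dimensional Muskat problem in the critical Sobolev space}, arXiv:2006.01787.

\bibitem{Her} O.~Hershkovits, \emph{Mean curvature flow of Reifenberg sets}, Geom. Topol. 21 (2017).

\bibitem{KT} H.~Koch and D.~Tataru, \emph{Well-posedness for the Navier--Stokes equations}, Adv. Math. 157 (2001).

\bibitem{Mey} Y.~Meyer, \emph{Remarques sur un th\'eor\`eme de J.-M.~Bony}, Rend. Circ. Mat. Palermo (2), Suppl. 1 (1981).

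\bibitem{Ng} H.~Q.~Nguyen, \emph{Global solutions for the Muskat problem in the scaling invariant Besov space $\dot B^1_{\infty,1}$}, arXiv:2103.14535.

\bibitem{NP} H.~Q.~Nguyen and B.~Pausader, \emph{A paradifferential approach for well-posedness of the Muskat problem}, Arch. Ration. Mech. Anal. 237 (2020); arXiv:1907.03304.

\bibitem{Ni} T.~Nishida, \emph{A note on a theorem of Nirenberg}, J. Differential Geom. 12 (1977).

\bibitem{XCCHN} Y.~Xu, S.~Cameron, K.~Chen, R.~Hu and Q.-H.~Nguyen, \emph{The Muskat problem with a large slope}, arXiv:2411.01501.

\end{thebibliography}

\end{document}
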